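\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pos}{pos}

\title{Exact and Purely Additive Distance Sensitivity Oracles\\ with Subquadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $f$-edge fault-tolerant distance sensitivity oracle ($f$-DSO) receives two vertices and up to $f$ failing edges, and estimates the distance between the vertices in the remaining graph. Bilò, Chechik, Choudhary, Cohen, Friedrich, and Schirneck [FOCS 2024] combined subquadratic space and sublinear query time with stretch $(1{+}\eps,2)$. Their saving in the space exponent vanishes as $\eps\to0$. We show that, for undirected graphs and any constant $f$, no multiplicative error is needed.

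Our first contribution is an \emph{exact} $f$-DSO. For every $\delta>0$, it takes space $O(mn^{\delta}+n^{2-\gamma})$ and has query time $O(\frac mn\, n^{\delta})$ on graphs with $n$ vertices, $m$ edges, and polynomially bounded weights, where $\gamma=\gamma(f,\delta)>0$. So every graph with truly subquadratically many edges has an exact $f$-DSO with truly subquadratic space and truly sublinear query time.

Our second contribution is purely additive stretch in truly subquadratic space for graphs of any density. We obtain the optimal additive stretch $2$ for unweighted graphs with truly sublinear query time, and additive stretch $O(W)$ for weights up to $W$ with query time $O(n^\delta)$.
\end{abstract}

\section{Introduction}

A \emph{distance oracle} stores information about a graph $G=(V,E)$ so that distances can be retrieved without running a shortest-path algorithm. An \emph{$f$-edge fault-tolerant distance sensitivity oracle} ($f$-DSO) does so in the presence of failures. A query consists of $s,t\in V$ and a set $F$ of at most $f$ edges, and asks for the distance $d(s,t,F)$ in $G-F$. The oracle has \emph{stretch} $(\alpha,\beta)$ if its answer always lies between $d(s,t,F)$ and $\alpha\, d(s,t,F)+\beta$.

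There are two natural baselines. A table with an entry for every pair of vertices takes quadratic space, and a search of the graph takes at least linear time. This paper determines how much accuracy has to be given up to beat both by polynomial factors. Throughout, $G$ is undirected, has $n$ vertices and $m\ge n$ edges, and has integer weights in $[1,W]$ with $W=n^{O(1)}$.

\subsection{Exact Distance Sensitivity Oracles}

Exact $f$-DSOs with fast queries have so far been built on tables indexed by pairs, or larger tuples, of vertices. The smallest one for general $f$ is due to Dey and Gupta~\cite{DG24} and takes space $O(f^4n^2\log^2(nW))$. The only obvious lower bound is $\Omega(m)$ bits, since an exact oracle for an unweighted graph determines its edges.

\medskip\noindent\textbf{Question.}
\emph{If a graph has far fewer than $n^2$ edges, can its exact distances under failures be stored in subquadratic space and retrieved in sublinear time?}
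\medskip

To our knowledge, this was open even for $f=1$ and graphs of bounded degree. We answer it for all constant $f$ and all subquadratic densities.

\begin{theorem}\label{thm:exact}
Fix an integer $f\ge1$ and $0<\delta\le1$. There is a $\gamma=\Omega(\delta^2/(f2^f))$ such that every undirected graph with polynomially bounded positive integer weights has an $f$-DSO with
\begin{itemize}
\item exact answers,
\item space $O(mn^{\delta}+n^{2-\gamma})$,
\item query time $O(\frac mn\cdot n^{\delta})$.
\end{itemize}
\end{theorem}

If $m\le n^{2-\eps}$, the choice $\delta=\eps/2$ makes the space truly subquadratic and the query time truly sublinear in $n$. For sparse graphs, the query time is an arbitrarily small polynomial. All our oracles are built in randomized polynomial time. With high probability, the resulting data structure answers \emph{every} query correctly and within the stated time.

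\subsection{Purely Additive Stretch in General Graphs}

On dense graphs some error is unavoidable. Telling distance $1$ from distance $3$ in a bipartite graph takes $\Omega(n^2)$ bits~\cite{TZ05}, so additive stretch below $2$ is impossible in subquadratic space. Bilò et al.~\cite{BCC24b} came close to this limit. For unweighted graphs and any fixed integer $\ell\ge1$, their $f$-DSO has stretch $((1{+}\frac1\ell)(1{+}\eps),2)$, query time $O(n^\delta/\eps^2)$, and space $n^{2-\frac{\delta}{(\ell+1)(f+1)}+o(1)}/\eps^{f+2}$. For sublinear query time, the space exponent tends to $2$ as the multiplicative stretch tends to $1$.

\medskip\noindent\textbf{Question.}
\emph{Can the multiplicative stretch be removed altogether?}
\medskip

It can. Applying Theorem~\ref{thm:exact} to a known fault-tolerant spanner gives the best possible additive stretch.

\begin{corollary}\label{cor:two}
For every fixed $f\ge1$, there is a $\gamma>0$ such that every undirected unweighted graph has an $f$-DSO with stretch $(1,2)$, space $O(n^{2-\gamma})$, and query time $O(n^{1-\gamma})$.
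\end{corollary}

With a larger additive constant, we can allow weights and make the query time as small as in~\cite{BCC24b}.

\begin{theorem}\label{thm:additive}
Fix an integer $f\ge1$ and $0<\delta\le1$, and let $\gamma$ be as in Theorem~\ref{thm:exact}. Every undirected graph with integer weights in $[1,W]$, $W=n^{O(1)}$, has an $f$-DSO with
\begin{itemize}
\item stretch $(1,O(W))$,
\item space $O(n^{2-\gamma})$,
\item query time $O(n^{\delta})$.
\end{itemize}
On unweighted graphs, the same oracle also has stretch $(1+O(n^{-\gamma}),2)$.
\end{theorem}

Our exponents $\gamma$ are small, and we have not optimized them. The oracle of~\cite{BCC24b} keeps three advantages: it is deterministic, it allows slowly growing $f$, and its space exponent depends more mildly on $f$. We do not obtain stretch $(1,2)$ together with query time $n^\delta$, and we do not treat directed graphs or vertex failures.

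\subsection{Related Work}

\paragraph{Distance Oracles.}
Subquadratic space was achieved with stretch $(3,0)$ by Thorup and Zwick~\cite{TZ05}, with stretch $(2,1)$ in unweighted graphs by P\u{a}tra\c{s}cu and Roditty~\cite{PR14}, and with stretch $(1{+}\eps,2W)$ by Bilò et al.~\cite{BCC24b}. The last result extends work of Agarwal and Godfrey~\cite{AG13} on sparse graphs. There are strong limits on oracles that only concatenate a few stored distances. Exact hub labelings of sparse graphs can need total size $n^{2-o(1)}$~\cite{KUV19}, and Kadria and Roditty~\cite{KR26} give lower bounds for approximate pivot-based oracles. Alman and Vassilevska Williams~\cite{AV26} recently found a subquadratic data structure for set intersection over small universes. It is algebraic, and we do not use it.

\paragraph{Distance Sensitivity Oracles.}
Exact oracles with at least quadratic space appear in~\cite{DTCR08,WY13,DR22,DG24}, and a $(1{+}\eps)$-approximate one in~\cite{CCFK17}. Stretch $3+\eps$ in subquadratic space was obtained in~\cite{BCC24a}. Recent compact oracles tolerate many edge or vertex failures with a large constant stretch~\cite{HLRS26,Long26}. Das and Gupta~\cite{DaG26} give a subquadratic $(1{+}\eps)$-approximate oracle for one source and two failures. Fault-tolerant $+2$-spanners of subquadratic size are known~\cite{BGPV17}, but a spanner by itself offers no sublinear query algorithm.

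\subsection{Organization of the Paper}

Section~\ref{sec:overview} explains the ideas and where they come from. Section~\ref{sec:prelims} fixes notation and states the results we cite. Section~\ref{sec:static} develops a tool for graphs without failures. Section~\ref{sec:dso} proves Theorem~\ref{thm:exact}, and Section~\ref{sec:additive} derives the additive oracles.

\section{Technical Overview}\label{sec:overview}

\subsection{Compressing Distance Vectors}

Let $z(v)$ be the distance to $v$ from a set of sources with initial offsets. We want to store $z$ in about $n/K$ words, with the help of a subquadratic table that is shared among all such vectors. A vertex $v'$ with a stored value gives the lower bound $z(u)\ge z(v')-d(v',u)$. This is the landmark bound of Goldberg and Harrelson~\cite{GH05}. If values are stored for a random $1/K$ fraction of the vertices, then for each $u$ only about $K$ vertices $v$ would give a better bound. Apart from ties, only those $v$ can have $u$ on their shortest path. The counting is the one behind the bunches of~\cite{TZ05}. Using a few known answers to rule out witnesses for other queries is also familiar from~\cite{CEEP12,LW17}.

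This leaves about $K$ vertices to examine per query, but finding the best of $n/K$ landmarks for each of them would take linear time in total. We instead locate the best landmark by descending through a constant number of levels of a tree, pruning at each level by the same argument. The pruning data is recovered by function inversion~\cite{FN99}, whose use for data structures we take from~\cite{GGHPV20,KP19}.

\subsection{From Static Graphs to Failures}

For paths with few edges, failures are handled by the random subgraphs of Weimann and Yuster~\cite{WY13}. The difficulty lies with long paths. Fault-tolerant trees~\cite{CCFK17,BCC24a,BCC24b} delete whole segments around a failure, which causes the factor $1+\eps$. Exact oracles~\cite{DR22,DG24} store worst-case failure sets for each pair, and our compression does not apply to those.

We give each source a small family of subgraphs, called \emph{scenarios}. Each arises from an earlier one by deleting a \emph{mask} of edges from its shortest-path tree. Masks are defined by hashing and by periodic patterns, so few of them serve all possible failures. We show that some mask deletes a failure and spares the replacement path, with one exception: the path may follow a long shortest path of $G$ that leads almost up to a failure. We call this a \emph{ramp}.

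A ramp can be recovered from subquadratic space, so the query skips over it and restarts at its other end. Restarting at geometrically spaced points goes back to~\cite{DTCR08} and is central in~\cite{DG24}. A replacement path has room for only constantly many disjoint ramps. Between them, it is a tree path of some scenario. We store tree distances only for a sparse set of pivots, and bridge the last few edges with the compressed vectors above.

\section{Preliminaries}\label{sec:prelims}

Space is measured in words of $O(\log n)$ bits. We treat $f$, $\delta$, and the exponent of $W$ as constants, and $\Ot(\cdot)$ hides a factor $(\log n)^{O(1)}$ whose exponent may depend on them. We assume that $n$ is large and omit roundings of parameters. The letter $c$ denotes a sufficiently large constant. Each event that holds with high probability (w.h.p.) fails with probability $n^{-\Omega(c)}$, so we may assume polynomially many of them at once. Tables are kept sorted and are searched in logarithmic time.

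We write $w(P)$ for the length of a path $P$ and $P[u,v]$ for its subpath between $u$ and $v$. A \emph{replacement path} is a shortest path in $G-F$ for some $F$ with $|F|\le f$. The edges of $F$ are called \emph{failures}.

\medskip\noindent\textbf{Unique shortest paths.}
Replace each weight $w(e)$ by $\Lambda w(e)+\xi_e$, where $\xi_e$ is uniform in $\{1,\dots,\Lambda/n^2\}$ and $\Lambda=n^{O(f)}$ is large enough. By the isolation lemma~\cite{MVV87}, w.h.p.\ shortest paths are unique in every $G-F$ with $|F|\le f$. Dividing an answer by $\Lambda$ and rounding down restores the original scale and preserves all our guarantees. We assume that this has been done, and write $P(u,v)$ for the shortest path in $G$.

Call a path \emph{basic} if it is a shortest path of $G$ or a single edge. Call it \emph{decomposable} if it is a concatenation of at most $2f+1$ basic paths.

\begin{lemma}[Afek et al.~\cite{ABKCM02}]\label{lem:afek}
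A replacement path for at most $f$ failures consists of at most $f+1$ shortest paths of $G$, interleaved with at most $f$ edges. In particular, it is decomposable.
\end{lemma}

\begin{theorem}[Fiat and Naor~\cite{FN99}]\label{thm:fn}
Let $\psi\colon[N]\to[N]$ be any function and $S\le N$. In randomized polynomial time, one can build a table of $\Ot(S)$ words with the following property w.h.p. Given any $y$, an algorithm using the table, $\Ot((N/S)^3)$ time, and as many evaluations of $\psi$ finds a preimage of $y$ if there is one.
\end{theorem}

\section{Distance Vectors in Static Graphs}\label{sec:static}

For the rest of the paper, set $K=n^{\delta^2/2100}$. An \emph{offset function} $g$ assigns a polynomially bounded integer to each vertex of a non-empty set of \emph{sources}. It defines the vector
\[
 z(v)=\min_{p\text{ source}}\ g(p)+d(p,v).
\]
A source attaining the minimum is an \emph{origin} of $v$.

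\begin{theorem}\label{thm:static}
Let $G$ be a graph with $n$ vertices and at most $m$ edges, and let $\mathcal G$ be a family of offset functions with $n\le|\mathcal G|\le n^{O(1)}$. There is a data structure of size $\Ot(m+|\mathcal G|\,n/K)$ that, given a vertex $v$ and the index of some $g\in\mathcal G$, returns $z(v)$ and an origin of $v$ in time $\Ot(\frac mn\,n^{3\delta/4})$. It needs look-up access to $g$, whose storage is not counted.
\end{theorem}

In this section, we may assume that $G$ is connected, by adding very heavy edges. We may also assume that its shortest paths are unique, by perturbing as in Section~\ref{sec:prelims} and scaling the offsets along. Number the vertices $0,\dots,n-1$ and add $p/n$ to the offset of each source $p$. Now $g$ is \emph{generic}, meaning that its values are distinct modulo $1$. Each vertex $v$ then has a unique origin $o(v)$, which can be read off from $z(v)$. We call $P(v,o(v))$ the \emph{route} of $v$, and its second vertex, if any, the \emph{successor} of $v$. For all vertices $u,v$,
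\begin{equation}\label{eq:tight}
 z(v)-d(v,u)\le z(u),\quad\text{with equality if and only if $u$ is on the route of $v$.}
\end{equation}
In the case of equality, $o(u)=o(v)$. Likewise, an edge satisfies $z(v)-w(v,u)=z(u)$ if and only if $u$ is the successor of $v$.

\subsection{Pruning by Sampling}

Let $\mathcal P\subseteq V\times V$ be a set of pairs with real scores, and let $S\subseteq V$. A pair $(v,u)\in\mathcal P$ \emph{survives} if its score is strictly larger than that of every pair $(v',u)\in\mathcal P$ with $v'\in S$.

\begin{lemma}\label{lem:sample}
Let $S$ contain each vertex independently with probability $q$. Call $v$ \emph{overloaded} if more than $cK\log(n)/q$ pairs $(v,u)$ survive. W.h.p.\ at most $n/K$ vertices are overloaded.
\end{lemma}

\begin{proof}
Fix $u$ and sort the pairs $(v,u)$ by decreasing score. All survivors come before the first pair with $v\in S$, so w.h.p.\ there are at most $c\log(n)/q$ of them. Summing over $u$ gives at most $cn\log(n)/q$ survivors.
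\end{proof}

Our first application deals with large degrees.

\begin{lemma}\label{lem:local}
For polynomially many generic offset functions, $\Ot(m)$ shared words and $\Ot(n/K)$ words per function suffice for the following. Each function has a set of \emph{marked} vertices $v$, for which $z(v)$ and $o(v)$ are stored. For an unmarked $v$, one can list $\Ot(K^2)$ neighbors, its \emph{candidates}, in time $\Ot(K^2m/n)$. If $v$ has a successor, it is a candidate.
\end{lemma}

\begin{proof}
Let $\Delta=Km/n$, $I=\lceil\log_2(m/n)\rceil$, and $q_i=2^{-i}/K$ for $0\le i\le I$. Draw samples $S_i$ with rates $q_i$. The shared part consists of $G$ and, for every vertex and every $i$, the list of its neighbors in $S_i$.

Fix a function, and give each ordered pair $(v,u)$ of adjacent vertices the score $z(v)-w(v,u)$. Mark the vertices of degree above $\Delta$, the sampled vertices and their successors, and the vertices that are overloaded for some $S_i$. These are $\Ot(n/K)$ vertices.

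For an unmarked $v$, start with the list of its unmarked neighbors. For $i=I,\dots,0$, give each $u$ in the list the key
\[
 w(v,u)+\max\{z(v')-w(v',u)\mid v'\in S_i\text{ is adjacent to }u\},
\]
where $\max\emptyset=-\infty$. Keep only the $cK\log(n)/q_i$ entries with the smallest keys. The candidates are the final list, together with the marked neighbor $u$ that minimizes $w(v,u)+z(u)$. Round $i$ treats $\Ot(K/q_i)$ entries. Each has degree at most $\Delta$, and hence w.h.p.\ $\Ot(\Delta q_i)$ neighbors in $S_i$. The total time is $\Ot(K\Delta)$.

Let $u$ be the successor of $v$. If $u$ is marked, it is the minimizing marked neighbor. Otherwise, $u$ is not the successor of any sampled vertex, so $(v,u)$ survives every $S_i$. A pair survives exactly if its key is below $z(v)$. As $v$ is not overloaded, $u$ is never discarded.
\end{proof}

\subsection{A Common Set of Few Sources}

\begin{lemma}\label{lem:few}
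Consider polynomially many generic offset functions that all have the same set $R$ of $\Ot(n/K)$ sources. With $\Ot(m+n^2/K)$ shared words and $\Ot(n/K)$ words per function, the origin of any vertex can be found in time $\Ot(\frac mn K^3n^{0.7\delta})$.
\end{lemma}

\begin{proof}
Let $D=n^{\delta/20}$ and $J=\lfloor20/\delta\rfloor+1$. Then $D^J>n$ and $K^J\le n^{\delta/100}$. We apply Lemma~\ref{lem:local} to the given functions.

\medskip\noindent\textbf{Regions.}
For each vertex $v$, the paths $P(v,r)$ with $r\in R$ form a tree rooted at $v$. Its \emph{skeleton} has as nodes $v$, the sources, and the branching vertices. The paths between them become single edges. We store the skeleton, the distance from $v$ to each node, and the first graph edge of each skeleton edge.

The whole skeleton is the \emph{region} of level $0$. Every region is a connected subtree, and we name it by its level and its root. In a region with $k$ nodes, choose at most $D+1$ \emph{separators}, including the root, whose removal leaves components with at most $k/D$ nodes. To find them, repeatedly choose a deepest node whose remaining subtree has more than $k/D$ nodes, and detach that subtree. The components are the \emph{subregions}, and they belong to the next level. The root of each subregion is a child of a separator. There are no regions of level $J$. All of this takes $\Ot(n^2/K)$ shared words.

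Now fix a function. While searching for $o(v)$, we collect \emph{guesses}, and in the end we return the guess $r$ that minimizes $g(r)+d(v,r)$. To \emph{expand} a region, do the following for each separator $x$. If $x\in R$, guess $x$. If $x$ is marked, guess $o(x)$. If $x$ is unmarked, list the subregions that hang off $x$ by a skeleton edge whose first graph edge leads to a candidate of $x$.

If the region contains $o(v)$, the expansion guesses $o(v)$ or lists the subregion containing it. Indeed, let $x$ be the last separator of the region on the route of $v$. If $x=o(v)$ or $x$ is marked, we guess correctly. Otherwise, the route enters the correct subregion through the successor of $x$.

\medskip\noindent\textbf{Descent.}
Put $K_0=1$ and $K_{j+1}=cK^2K_j\log n$. For all vertices $v$ simultaneously, we define sets $C_j(v)$ of at most $K_j$ regions of level $j$ in the skeleton of $v$. The set $C_0(v)$ contains the whole skeleton. Let $E_j(v)$ be the set of roots of the subregions listed when expanding $C_j(v)$. For $j<J$, it has at most $M=\Ot(DK^{2J})=\Ot(n^{0.07\delta})$ elements, and it is computed from $C_j(v)$ in time $\Ot(Mm/n)$.

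Give each pair $(v,u)$ with $u\in E_j(v)$ the score $z(v)-d(v,u)$. Draw a fresh sample $S'_j$ with rate $1/(KK_j)$, and store $z(v')$, $o(v')$, and $C_j(v')$ for all $v'\in S'_j$. This takes $\Ot(n/K)$ words. A \emph{rival} for $u$ is a vertex $v'\in S'_j$ with $u\in E_j(v')$ that maximizes the score of $(v',u)$. For each $u\in E_j(v)$, we find a rival $v'$, guess $o(v')$, and give $u$ the key $d(v,u)+z(v')-d(v',u)$. If there is no rival, the key is $-\infty$. The $K_{j+1}$ regions with the smallest keys form $C_{j+1}(v)$, with ties broken by vertex number.

By Lemma~\ref{lem:sample}, only $O(n/K)$ vertices are overloaded in some round. We store their origins in a separate table that is consulted first. Let $v$ be any other vertex, and suppose the region with root $u\in E_j(v)$ contains $o(v)$. Then $(v,u)$ has score $z(u)$, the largest possible by~\eqref{eq:tight}. If the rival $v'$ has the same score, then $o(v')=o(u)=o(v)$ is guessed. Otherwise, $(v,u)$ survives. The survivors are exactly the pairs with key below $z(v)$, so the region is kept in $C_{j+1}(v)$. As there is no level $J$, the origin is eventually guessed.

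\medskip\noindent\textbf{Finding rivals.}
For $(v',k)\in S'_j\times[M]$, let $\psi(v',k)$ be the $k$-th element of $E_j(v')$, or a dummy value if there is none. Since $C_j(v')$ is stored, $\psi$ is evaluated in time $\Ot(Mm/n)$, without any recursion. At most $n/M\le n/K$ vertices $u$ have more than $M^2$ preimages, and for those we store a rival.

For the others, draw $O(\log n)$ pairwise independent hash functions $\eta$ from the domain of $\psi$ to $[2M^2]$. W.h.p., for each such $u$, some $\eta$ gives the preimage belonging to a rival a value that no other preimage of $u$ has. Apply Theorem~\ref{thm:fn} to each map $(\psi,\eta)$, with $N=O(nM^2)$ and $S=n/K$. Given $u$, we invert $(u,y)$ for all $\eta$ and all $y\in[2M^2]$, and keep the verified preimage with the highest score. This uses $\Ot(M^2(M^2K)^3)$ evaluations of $\psi$.

A query looks for $O(M)$ rivals, so its total time is $\Ot(M^{10}K^3m/n)$.
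\end{proof}

\subsection{Proof of Theorem~\ref{thm:static}}

\noindent\textbf{Preprocessing and space.}
Apply Lemma~\ref{lem:local} to $\mathcal G$. Sample a set $R$ of \emph{landmarks} with rate $1/K$. Store the shortest-path tree of each landmark, with distances and ancestor tests. For each $g$, store $z(r)$ and $o(r)$ for all $r\in R$. We can then test whether a given vertex lies on the route of a given landmark. Define
\[
 \varphi(u)=\max_{r\in R}\ z(r)-d(r,u).
\]
By~\eqref{eq:tight}, $\varphi(u)\le z(u)$. Equality holds exactly if $u$ is on the route of some landmark, and then $u$ is on the route of every maximizing landmark. To evaluate $\varphi$, apply Lemma~\ref{lem:few} to the offsets $-z(r)+r/n^2$. The values $z(r)$ are multiples of $1/n$, so these offsets are generic and an origin for them is a maximizing landmark.

Finally, give every pair $(v,u)\in V\times V$ the score $z(v)-d(v,u)$, and store $z(v)$ for the vertices that are overloaded with respect to $R$. The total space is $\Ot(m+n^2/K+|\mathcal G|n/K)$.

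\medskip\noindent\textbf{Query algorithm.}
Suppose $v$ is not overloaded. Consider the digraph in which unmarked vertices have arcs to their candidates and marked vertices have no outgoing arcs. Run $A^*$ search from $v$ in this digraph. That is, maintain tentative distances $\tau(u)$, and extract vertices in increasing order of $\tau(u)+\varphi(u)$. Since $|\varphi(u)-\varphi(u')|\le w(u,u')$ on every edge, this is Dijkstra's algorithm with non-negative reduced weights. Whenever $\tau(u)$ is set or lowered, record
\begin{itemize}
\item $\tau(u)+z(u)$, if $u$ is marked or lies on the route of its maximizing landmark;
\item $\tau(u)+g(u)$, if $u$ is a source.
\end{itemize}
In the first case, $z(u)$ is stored or equals $\varphi(u)$. Stop after processing $cK^2\log n$ extracted vertices, and return the smallest record. There are $\Ot(K^4)$ evaluations of $\varphi$, so the time is $\Ot(\frac mnK^7n^{0.7\delta})=\Ot(\frac mn n^{3\delta/4})$.

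\medskip\noindent\textbf{Correctness.}
No record is smaller than $z(v)$. Let $u^*$ be the first vertex on the route of $v$ that is marked, lies on the route of a landmark, or equals $o(v)$. The route up to $u^*$ is contained in the digraph. Each vertex $u$ before $u^*$ has $\varphi(u)<z(u)$, and thus $d(v,u)+\varphi(u)<z(v)$.

As long as one of these vertices has not been extracted, the first such vertex is in the queue with key below $z(v)$. So every vertex $x$ extracted in the meantime satisfies $d(v,x)+\varphi(x)<z(v)$, which means that $(v,x)$ survives. There are at most $cK^2\log n$ such $x$. Hence $u^*$ receives the value $\tau(u^*)=d(v,u^*)$ before we stop, and $z(v)$ is recorded. \qed

\section{Exact Distance Sensitivity Oracles}\label{sec:dso}

We now prove Theorem~\ref{thm:exact}. Define
\[
 h=K^{\frac1{(f+1)(2^f+1)}},\qquad h_j=h^{2^j}\ \ (0\le j\le f),\qquad L=h\cdot h_f,\qquad \lambda=h^{\frac1{f+1}},
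\]
so that $K=L^{f+1}$. Let $\gamma$ be given by $n^{\gamma}=\sqrt h$.

\subsection{Preprocessing and Space}

\noindent\textbf{Pivots.}
Sample sets $B$ and $B'$ with rates $c\log(n)/h$ and $c\log(n)/L$. W.h.p.\ $B$ hits every shortest path of $G$ with at least $h$ edges, and $B'$ hits every replacement path with at least $L$ edges. Store the shortest-path tree of each pivot in $B$, with distances, ancestor tests, and level-ancestor queries. This takes $\Ot(n^2/h)$ words.

As in~\cite{BCC24a,BCC24b}, a basic path with more than $h$ edges is then represented by its endpoints and a pivot on it. From these $O(1)$ words, we can test whether the path contains a given edge, and find its $i$-th vertex and that vertex's distance from the start, in time $\Ot(1)$. Shorter basic paths are written out. So a decomposable path has a representation of $O(h)$ words, from which we can test in time $\Ot(h)$ whether it avoids $F$.

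\medskip\noindent\textbf{Spines and pieces.}
Let $T$ be a shortest-path tree with root $a$ in some subgraph of $G$. We use the heavy-path decomposition~\cite{ST83}. At each inner vertex, one edge to a child with a largest subtree is \emph{heavy}, and the edges to the other children are \emph{light}. The \emph{level} of an edge is the number of light edges on the path from the root down to and including that edge. It is at most $\log_2n$. A \emph{spine} is a maximal path of heavy edges, possibly a single vertex, together with the light edge above it if there is one. The spines partition the edges of $T$. Two edges of equal level on a common path from the root lie in the same spine.

We cut each spine into \emph{pieces} from the top down, by repeatedly removing the longest basic prefix. The pieces of $T$ get distinct identifiers of $O(\log n)$ bits. For an edge $e$ of $T$, let $\pos(e)$ be the distance in $T$ from $a$ to the midpoint of $e$.

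\medskip\noindent\textbf{Masks and scenarios.}
For each $j<f$, draw $O(\log n)$ pairwise independent hash functions $\eta_{j,i}$ from edges to $[2h_j]$. W.h.p.\ they have the following \emph{separation property}. For every basic path $\pi$ with at most $h_j$ edges and every edge $e$ of $\pi$, some $\eta_{j,i}$ takes a value on $e$ that it takes on no other edge of $\pi$. Let $\mu=\lceil2\lambda\rceil+3$.

Every vertex $a$ has a hierarchy of \emph{scenarios} of depths $0,\dots,f$. A scenario $\nu$ consists of a subgraph $H_\nu\subseteq G$ and a shortest-path tree $T_\nu$ from $a$ in $H_\nu$. The only scenario of depth $0$ has $H_\nu=G$. For a scenario of depth $j<f$, a \emph{mask} is the set of all edges $e$ of $T_\nu$ that pass three tests.
\begin{enumerate}
\item[(M1)] The level of $e$ has a prescribed value.
\item[(M2)] The identifier of the piece of $e$ has prescribed bits in $2(2f+1)^2$ prescribed positions, not necessarily distinct.
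\item[(M3)] The edge passes one prescribed test of either of two kinds. A \emph{name test} requires $\eta_{j,i}(e)=\kappa$ for given $i$ and $\kappa$. A \emph{position test} requires
\[
 \lfloor\pos(e)/\sigma_k\rfloor\equiv\kappa_k\pmod\mu\qquad\text{for }k=0,\dots,f,
\]
for given residues $\kappa_k$ and powers of two $\sigma_k\in[\frac12,nW]$.
\end{enumerate}
For each choice of the prescribed parameters, $\nu$ has a child whose subgraph is $H_\nu$ without the mask. There are $\Ot(h_j+\lambda^{f+1})=\Ot(h_j)$ choices. So $a$ has $\Ot(h_0\cdots h_{j-1})=\Ot(h_j/h)$ scenarios of depth $j$. Neither $H_\nu$ nor $T_\nu$ is kept. We store only the following two kinds of data.

\medskip\noindent\textbf{Long pieces.}
In a scenario of depth $j<f$, a piece is \emph{long} if it has more than $h_j$ edges. There are at most $n/h_j$ long pieces. For each one, we store its $O(1)$-word representation and the tree distance of its top vertex. Number the edges of all long pieces consecutively. With stored prefix sums, we can compute the lower endpoint of the $k$-th edge in time $\Ot(1)$. This map is injective, and we store a table of $\Ot(n/h_j)$ words that inverts it (Theorem~\ref{thm:fn}). Given any edge, we can then find its long piece and its position, or learn that it lies on no long piece, in time $\Ot(h_j^3)$. Over all scenarios of all vertices, the space is $\Ot(n^2/h)$.

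\medskip\noindent\textbf{Offsets.}
Each scenario $\nu$ of $a$ has an offset function $g_\nu$. Its sources are $a$ and those pivots $p\in B'$ that are reached in $T_\nu$ by a decomposable path. The offset $g_\nu(p)$ is the length of that path, and the path itself is stored as the \emph{certificate} of $p$. We have $g_\nu(a)=0$, with an empty certificate. The total space is $\Ot(n\cdot\frac{h_f}h\cdot\frac nL\cdot h)=\Ot(n^2/h)$.

\medskip\noindent\textbf{Finishing the preprocessing.}
We add a replacement path covering~\cite{WY13,KP21}. Generate $\Ot(L^f)$ subgraphs $G_i$ by deleting each edge with probability $1/(2L+2)$, using an $(f{+}1)$-wise independent hash function that we store. Fix $F$ and a set $Y$ of at most $L+1$ other edges. All of $F$ is deleted with probability at least $(2L+2)^{-f}$. Conditioned on this, all of $Y$ remains with probability at least $1/2$. So w.h.p.\ the following \emph{covering property} holds. Let $|F|\le f$, and let $Y$ consist of a shortest path of $G-F$ with at most $L$ edges and at most one more edge of $G-F$. Then some $G_i$ contains $Y$ and avoids $F$.

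Apply Theorem~\ref{thm:static} to each $G_i$, with the family of all $\Ot(nh_f/h)$ functions $g_\nu$. The total space of the oracle is
\[
 \Ot\!\left(\frac{n^2}h+L^f\Big(m+\frac{n^2h_f}{hK}\Big)\right)=\Ot\!\left(Km+\frac{n^2}h\right)=O(mn^\delta+n^{2-\gamma}).
\]
All steps take polynomial time.

\subsection{Query Algorithm and Time}

Let $(s,t,F)$ be the query.

\medskip\noindent\textbf{Visited scenarios and portals.}
For a vertex $a$, we \emph{visit} some of its scenarios, beginning at depth $0$. At a visited scenario of depth less than $f$, we first find the failures that lie on long pieces. We then visit every child whose test (M3) is a name test passed by some failure, or a position test passed by some failure on a long piece. The tests (M1) and (M2) are arbitrary. A failure passes one name test for each $i$, and one position test for each tuple $(\sigma_0,\dots,\sigma_f)$. Hence only $\Ot(1)$ scenarios of $a$ are visited.

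Suppose a failure $e$ lies on a long piece $\pi$ of a visited scenario. Take either endpoint $x$ of $e$, and walk from $x$ along $\pi$, away from $e$. For each radius $\rho\in\{0,1,2,4,\dots\}$ up to $2nW$, take the last vertex at distance at most $\rho$ from $x$, and the first vertex at distance at least $\rho$ if it exists. All vertices obtained in this way are the \emph{portals} of $a$. There are $\Ot(1)$ of them, and they are found by binary search.

\medskip\noindent\textbf{The auxiliary graph.}
Let $N=2f\,(3+2\lceil\log_{\lambda/16}(nW)\rceil)$. This is $O(1)$, because $\lambda=n^{\Omega(1)}$. Put $A_0=\{s\}$, and let $A_{k+1}$ consist of $A_k$ and the portals of all its vertices. We build a weighted digraph on $A_{N+1}\cup\{t\}$, which has $\Ot(1)$ vertices. Each $a\in A_N$ contributes two types of arcs.
\begin{enumerate}
\item Suppose two portals of $a$ were obtained on the same piece, and no failure lies between them on it. Join them in both directions, with their distance along the piece as the weight.
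\item Take any vertex $b$ of the auxiliary graph, any visited scenario $\nu$ of $a$, and any $G_i$ that avoids $F$. Compute $\min_p g_\nu(p)+d_{G_i}(p,b)$ and an origin $p$ by Theorem~\ref{thm:static}. If the certificate of $p$ avoids $F$, add an arc from $a$ to $b$ with this weight.
\end{enumerate}
The answer is the distance from $s$ to $t$ in the auxiliary graph. The query time is
\[
 \Ot\Big(h_f^3+L^f\Big(h+\frac mn\,n^{3\delta/4}\Big)\Big)=O\Big(\frac mn\,n^\delta\Big).
\]

\subsection{Correctness}

The weight of every arc is the length of a walk in $G-F$, so the answer is at least $d(s,t,F)$. For the converse, assume that this distance is finite, and let $Q$ be the replacement path.

A \emph{ramp for $a$} is a subpath of $Q$, of some length $\ell\ge1$, with two properties. First, its ends are portals of $a$ that lie on a common piece as in rule~1, at distance $\ell$ along it. Second, one of its ends $y$ satisfies $d(x,y,F)\le8\ell/\lambda$ for some endpoint $x$ of a failure. The next lemma is the heart of the construction.

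\begin{lemma}\label{lem:main}
Let $Q'=Q[a,b]$ be a subpath of $Q$ that contains no ramp for $a$. Then there is a visited scenario $\nu$ of $a$ such that $Q'\subseteq H_\nu$ and $T_\nu$ contains no failure.
\end{lemma}

\begin{proof}
Let $\nu$ be a visited scenario of depth $j<f$ such that $Q'\subseteq H_\nu$ and $T=T_\nu$ contains a failure. We find a visited child whose mask contains a failure but no edge of $Q'$. The lemma follows by iterating this from depth $0$, since no failure is left in the subgraph after $f$ steps.

Let $e$ be a failure in $T$ of minimum level, let $k$ be that level, and let $\pi$ be the piece of $e$. In (M1), we prescribe level $k$.

\medskip\noindent\textbf{Few spines.}
Suppose the tree path to a vertex $u\in Q'$ avoids $F$. It is no longer than $Q'[a,u]\subseteq H_\nu$, so by uniqueness it equals $Q'[a,u]$. Let $u^*$ be the last vertex of $Q'$ with this property. Every tree edge used by $Q'$ thus lies on the tree path to $u^*$, or it has a failure above it. If an edge of level $k$ has a failure above it, that failure has level $k$ by minimality, and the two lie in the same spine. Hence the edges of level $k$ used by $Q'$ lie in at most $f+1$ spines: one on the way to $u^*$, and one for each failure.

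\medskip\noindent\textbf{Few pieces.}
The failures cut these spines into at most $2f+1$ failure-free stretches. Let $u$ and $u'$ be the highest and the lowest vertex of $Q'$ on one stretch. The part of the stretch between them is a shortest path in $H_\nu$ and avoids $F$. By uniqueness, it equals the subpath of $Q'$ between $u$ and $u'$. So $Q'$ meets each stretch in at most one common subpath, which we call a \emph{contact}.

A contact is a replacement path, so it consists of at most $2f+1$ basic paths by Lemma~\ref{lem:afek}. A basic subpath of a spine has edges in at most two pieces, because a piece that starts inside it extends at least to its lower end. Thus at most $2(2f+1)^2$ pieces of level $k$ share an edge with $Q'$. For each of them other than $\pi$, choose a bit in which its identifier differs from that of $\pi$. In (M2), we prescribe the bits of $\pi$ in these positions. It remains to find a test (M3) that $e$ passes and that all edges of $Q'$ in $\pi$ fail.

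\medskip\noindent\textbf{The piece of the failure.}
If $\pi$ is not long, the separation property gives such a name test. So let $\pi$ be long. The edges of $Q'$ in $\pi$ lie in at most $f+1$ common subpaths $X$, namely the parts of the contacts inside $\pi$. For each $X$, let $\rho_X\ge\frac12$ be the distance along $\pi$ from the midpoint of $e$ to the nearer end of $X$. We claim that
\begin{equation}\label{eq:contact}
 w(X)\le\lambda\rho_X .
\end{equation}

Suppose not. Among $e$ and the failures between $e$ and $X$, take the one closest to $X$, and let $x$ be its endpoint facing $X$. The part of $\pi$ from $x$ to the far end of $X$ avoids $F$. Measured from $x$ along $\pi$, the path $X$ spans the distances from some $\theta$ to $\theta+w(X)$, where $\theta\le\rho_X<w(X)/\lambda$. One of the radii $\rho$ in the definition of portals lies in $[\theta,2\theta]$. Let $y$ be the last vertex at distance at most $\rho$. Another radius $\rho'$ satisfies $(\theta+w(X))/2<\rho'\le\theta+w(X)$. Let $y'$ be the first vertex at distance at least $\rho'$.

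Both $y$ and $y'$ are portals of $a$ and lie on $X$. As $\lambda\ge8$, the subpath between them has length $\ell>w(X)/2-2\theta\ge w(X)/4$. Moreover, $d(x,y,F)\le2\theta\le8\ell/\lambda$. So this subpath is a ramp for $a$ inside $Q'$. This contradiction proves~\eqref{eq:contact}.

For each $X$, let $\sigma$ be the power of two with $\rho_X/2<\sigma\le\rho_X$. By~\eqref{eq:contact}, every edge $e'$ of $X$ satisfies
\[
 \sigma<|\pos(e')-\pos(e)|<(\lambda+1)\rho_X<(2\lambda+2)\sigma .
\]
Hence $\lfloor\pos(e')/\sigma\rfloor$ and $\lfloor\pos(e)/\sigma\rfloor$ differ by at least $1$ and by less than $\mu$. The position test with these at most $f+1$ scales, padded arbitrarily, and with the residues of $e$, is as required. In both cases, the corresponding child is visited.
\end{proof}

\begin{lemma}\label{lem:arc}
Let $a\in A_N$ and $b\in A_{N+1}\cup\{t\}$ lie on $Q$ in this order, and suppose $Q[a,b]$ contains no ramp for $a$. Then the auxiliary graph has an arc from $a$ to $b$ of weight at most $w(Q[a,b])$.
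\end{lemma}

\begin{proof}
Take the scenario $\nu$ from Lemma~\ref{lem:main}. Since $T_\nu$ avoids $F$, \emph{all} certificates of $\nu$ avoid $F$, and $Q[a,b]$ is a tree path. Let $p$ be the last vertex of $Q[a,b]$ in $B'\cup\{a\}$. By Lemma~\ref{lem:afek}, $p$ is a source with $g_\nu(p)=w(Q[a,p])$. The path $Q[p,b]$ has at most $L$ edges, so it lies in some $G_i$ that avoids $F$. The minimum computed for $\nu$ and $G_i$ is thus at most $w(Q[a,b])$. Its arc is added, whichever origin is returned.
\end{proof}

\begin{lemma}\label{lem:count}
The path $Q$ contains at most $N$ pairwise edge-disjoint ramps, counted over all vertices $a$ together.
\end{lemma}

\begin{proof}
Fix one of the at most $2f$ endpoints $x$ of failures, and consider the ramps whose second property holds for $x$. Let $u$ be a vertex of $Q$ closest to $x$ in $G-F$. A ramp of length $\ell$ has an end $y$ whose distance from $u$ along $Q$ is
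\[
 d(u,y,F)\le2\,d(x,y,F)\le16\ell/\lambda .
\]
If another ramp of length $\ell'$ lies between $u$ and this one, then $\ell\ge(\lambda/16)\,\ell'$. All lengths are in $[1,nW]$. So there are at most $1+\log_{\lambda/16}(nW)$ ramps on either side of $u$, and at most one more has $u$ in its interior.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We partition $Q$ into ramps and \emph{open} subpaths, starting with $Q$ as the only open subpath. While some open subpath $Q[a,b]$ contains a ramp for $a$, we cut the ramp out and keep the two remaining parts open. After $k$ cuts, all endpoints other than $t$ lie in $A_k$. By Lemma~\ref{lem:count}, the process stops after at most $N$ cuts.

Each ramp is represented by an arc of the first type. By Lemma~\ref{lem:arc}, each of the at most $N+1$ open subpaths is represented by an arc of the second type. Together they form a path from $s$ to $t$ of weight at most $w(Q)$.
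\end{proof}

\section{Proofs of Corollary~\ref{cor:two} and Theorem~\ref{thm:additive}}\label{sec:additive}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Let $\eps=1/(2^f+1)$. Bodwin, Grandoni, Parter, and Vassilevska Williams~\cite{BGPV17} construct, in randomized polynomial time, a subgraph $G'$ of any undirected unweighted graph $G$ with the following properties. It has $\Ot(n^{2-\eps})$ edges, and $d_{G'-F}(s,t)\le d_{G-F}(s,t)+2$ for all $s,t$ and $|F|\le f$. Apply Theorem~\ref{thm:exact} to $G'$ with $\delta=\eps/2$, and ignore failures outside $G'$. The space is $\Ot(n^{2-\eps/2})+n^{2-\Omega(1)}$, and the query time is $\Ot(n^{1-\eps/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
The number of edges entered the space and query time in Section~\ref{sec:dso} only through Theorem~\ref{thm:static}. We change that part and keep the rest.

\medskip\noindent\textbf{Preprocessing and space.}
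Call a vertex \emph{dense} if its degree exceeds $K$. Sample a set $C$ of $\Ot(n/K)$ \emph{centers}, so that w.h.p.\ every dense vertex has at least $f+1$ neighbors in $C$. Let $G^-$ consist of all edges with an endpoint that is not dense, and of $f+1$ edges to centers from each dense vertex. It has $O(nK)$ edges.

For every scenario $\nu$ and every $G_i$, define an offset function $g_{\nu,i}$. Outside $C$ it agrees with $g_\nu$, and these values are not copied. A center $x$ gets the offset $\min_p g_\nu(p)+d_{G_i}(p,x)$ if this is finite, and a pointer to the certificate of a minimizing $p$. Apply Theorem~\ref{thm:static} to $G_i\cap G^-$ with the functions $g_{\nu,i}$. The new offsets take $\Ot(n/K)$ words per pair $(\nu,i)$, as do the compressed vectors. The total space is $\Ot(nK^2+n^2/h)=O(n^{2-\gamma})$.

\medskip\noindent\textbf{Query algorithm.}
Arcs of the second type are now computed from $g_{\nu,i}$ in $G_i\cap G^-$. The query time is $\Ot(K^2n^{3\delta/4})=O(n^\delta)$.

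\medskip\noindent\textbf{Stretch.}
An arc of the second type still describes a certificate followed by a walk in $G_i$, so the oracle never underestimates. We show that Lemma~\ref{lem:arc} now holds with an additive error of $2W$. Take $\nu$ and $p$ as in its proof. If $Q[p,b]$ has no dense vertex, it lies in $G^-$ and there is no error. Otherwise, let $u$ be its last dense vertex, so that $Q[u,b]\subseteq G^-$. Some edge $\{u,x\}$ of $G^-$ with $x\in C$ is not a failure. By the covering property, some $G_i$ avoids $F$ and contains both $Q[p,b]$ and $\{u,x\}$. Then
\[
 g_{\nu,i}(x)+d_{G_i\cap G^-}(x,b)\le\big(w(Q[a,u])+W\big)+\big(W+w(Q[u,b])\big).
\]
There are at most $N+1$ open subpaths, so the total error is at most $2(N+1)W=O(W)$.

For the last claim, we also include for each vertex $a$ the offset function whose only source is $a$, with offset $0$. We extend it to the centers in the same way. The query evaluates the function of $s$ at $t$, for every $G_i$ that avoids $F$, and returns the best answer found overall. If $Q$ has at most $L$ edges, the argument above with $p=s$ bounds the error by $2W$. In an unweighted graph, the error is therefore at most $2$ for distances up to $L\ge n^\gamma$, and $O(1)$ for larger distances. This gives stretch $(1+O(n^{-\gamma}),2)$.
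\end{proof}

\end{document}
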